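\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheoremstyle{para}{\topsep}{\topsep}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\wh}{\widehat}
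\newcommand{\ov}{\overline}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\isomto}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fib}{Fib}

\begin{document}

\title{Purity for flat cohomology via absolutely integrally closed rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of \v{C}esnavi\v{c}ius and Scholze that, over a local complete intersection $(R,\fm)$, the flat cohomology $H^i_\fm(R,G)$ of a commutative finite flat group scheme vanishes for $i<\dim(R)$, and also for $i=\dim(R)$ if $R$ is regular and not a field. The main point is that if the closed fiber of $G$ is connected, then over suitable absolutely integrally closed rings its cohomology with supports vanishes in every degree. This replaces Dieudonn\'e theory, prismatic cohomology, tilting, arc descent, and animated rings. The required rings come from an uncompleted form of Andr\'e's lemma, which we prove by computing dimensions of fibers. The coefficients $\bZ/p\bZ$ reduce to connected ones by Hensel's lemma, and coefficients of invertible order are treated, as before, by Gabber's theorems on \'etale cohomology.
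\end{abstract}

\maketitle
\tableofcontents

\section{Purity for flat cohomology without Dieudonn\'e theory}

\subsection{The purity theorem}

The local cohomology of a Cohen--Macaulay local ring vanishes below the dimension. \v{C}esnavi\v{c}ius and Scholze showed in \cite[Theorem~1.1.1]{CS24} that over a complete intersection the same holds for flat cohomology with finite flat coefficients. Our goal is to prove their theorem by a short argument that stays within ordinary commutative algebra and sheaf cohomology.

\begin{thm}[\S\ref{sec:end}]\label{main}
Let $(R,\fm)$ be a Noetherian local complete intersection and let $G$ be a commutative, finite, flat $R$-group scheme. Then
\[
H^i_\fm(R,G)=0\quad\text{for}\quad i<\dim(R).
\]
If $R$ is regular and not a field, then this also holds for $i=\dim(R)$.
\end{thm}

For $G=\mu_n$, the theorem yields two conjectures of Gabber from \cite{Gab04}, on the Picard and Brauer groups of the punctured spectrum; see \cite[\S7.2]{CS24}. The case when the order of $G$ is invertible in $R$ is older \cite[Theorem~3]{Gab04}. It follows from Gabber's general theorems on \'etale cohomology; we recall the deduction in \S\ref{sec:constant} and do not claim to simplify it. The difficulty that \cite{CS24} overcame is the case when the order of $G$ is a power of the residue characteristic $p$.

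We know of two approaches to that case. The one of \cite{CS24} reduces to perfectoid rings and computes their flat cohomology in terms of prismatic Dieudonn\'e modules. It requires the classification of finite flat groups over perfect and perfectoid rings, as well as arc descent, $p$-adic continuity, and excision for flat cohomology, which are proved by means of animated rings. Madapusi and Mondal \cite{MM25}, following an idea of Bhatt and Lurie \cite[Corollary~8.5.7]{BL22}, recover the vanishing for $i<\dim(R)$ from a classification of finite flat groups by $F$-gauges and a comparison with syntomic cohomology.

Both approaches convert $G$ into an object of semilinear algebra. We use only the connected-\'etale sequence, because the connected part satisfies a vanishing theorem with no hypothesis on depth or on the degree. Call a ring \emph{$p$-closed} if it is absolutely integrally closed and is either a perfect $\bF_p$-algebra or $p$-torsion free and closed under $p$-th roots in its localization away from $p$. Call an ideal a \emph{root ideal} if it is generated by $p$-th powers of its elements.

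\begin{thm}[Theorem~\ref{vanishing}]\label{vanishing-ann}
Let $(R,\fm)$ be a Noetherian local ring of residue characteristic $p$ and let $G$ be a commutative, finite, flat $R$-group with connected closed fiber. If an $R$-algebra $B$ is the quotient of a $p$-closed ring by a root ideal, then
\[
H^i_\fm(B,G)=0\quad\text{for every}\quad i.
\]
\end{thm}

For $G=\mu_p$, this is close to the known agreement of the cohomology of a perfectoid ring with that of its generic fiber \cite[\S9]{BS22}. To apply it, we need the following form of Andr\'e's lemma.

\begin{thm}[Corollary~\ref{covers-exist}]\label{andre-ann}
A complete, regular, local ring with a perfect residue field of characteristic $p$ has a faithfully flat, ind-syntomic algebra that is $p$-closed.
\end{thm}

Andr\'e's lemma originates in \cite{And18}. A variant of Theorem~\ref{andre-ann} is \cite[Theorem~2.3.4]{CS24}, which follows a method of Gabber and Ramero and uses the perfectoid approximation lemma. We instead take the construction of Bhatt and Scholze \cite[Theorem~7.14, Remark~7.15]{BS22} and observe that it is ind-syntomic before any completion.

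\subsection{An overview of the proof}

The argument has four steps.
\begin{enumerate}[label=(\arabic*)]
\item Construct $p$-closed covers, and show that a root ideal of a $p$-closed ring differs from its radical by a $\bZ[\frac1p]$-module, which cohomology with supports does not see (\S\ref{sec:rings}).
\item Use Mayer--Vietoris for closed covers to reduce Theorem~\ref{vanishing-ann} to absolutely integrally closed domains, over which $G$ is a constant Zariski sheaf (\S\ref{sec:vanishing}). Deduce from Theorem~\ref{vanishing-ann} that, for connected $G$, one may complete $R$ (\S\ref{sec:completion}).
\item For connected $G$, write $R=S/(f_1,\dotsc,f_c)$ with $S$ regular, let $A$ be a $p$-closed cover of $S$, and show by induction on $n$ that, in the range of Theorem~\ref{main} (\S\ref{sec:connected}),
\[
H^n_\fm(R,G)\hra H^n_\fm(A/(f_1,\dotsc,f_c),G)\hra H^n_\fm(A/(f_1^{1/p^\infty},\dotsc,f_c^{1/p^\infty}),G)=0.
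\]
\item Map $\bZ/p\bZ$ to a connected group of order $p$ in such a way that the cone is built from two coherent sheaves, and conclude by depth (\S\ref{sec:etale}).
\end{enumerate}

Several of these steps rest on earlier ideas. The two injections of Step (3) are those of \cite[\S4.1, \S6.2]{CS24}, and the first has an antecedent in \cite{Ces19}. The statement about radicals in Step (1) is an uncompleted form of the facts that quotients of perfectoid rings by root ideals complete to perfectoid rings and that perfectoid rings are reduced \cite[\S2.1]{CS24}. The passage to a minimal closed subset and to absolutely integrally closed domains in Step (2) is modeled on \cite{Gab94}, and the constancy of $G$ over a normal base appears in \cite[Proposition~3.2]{Bha12}. The group in Step (4) is one of those of Oort and Tate \cite{OT70}, used in the spirit of Kummer--Artin--Schreier theory \cite{SOS89}. What is new, to our knowledge, is Theorem~\ref{vanishing-ann} with its direct proof, its use for passing to completions, the fiber computation behind Theorem~\ref{andre-ann}, and the reduction of purity for $\bZ/p\bZ$ to the connected case.

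No result of \cite{CS24}, \cite{BS22}, \cite{BL22}, or \cite{MM25} is used in the proofs. The connected case, which includes $\mu_p$, needs only standard commutative algebra, Witt vectors of perfect fields, and the resolution of $G$ by smooth groups. The results on \'etale cohomology that we quote for \'etale $G$ are listed in \S\ref{quoted}. We do not recover the other theorems of \cite{CS24}, such as the formula for the flat cohomology of perfectoid rings or fpqc descent.

\subsection{Notation and conventions}\label{conv}

Rings are commutative, monic polynomials have positive degree, $p$ is a prime, and $q$ is a power of $p$. Cohomology of group schemes is fppf cohomology. For an algebra $B$ over a local ring $(R,\fm)$, we write $H^i_\fm(B,-)$ for cohomology with supports in $V(\fm B)$. For a quasi-coherent sheaf given by a module $M$, this is the local cohomology $H^i_\fm(M)$, which vanishes for $i<d$ if $\fm$ contains an $M$-regular sequence of length $d$.

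A \emph{cover} is a faithfully flat ring map. An \emph{ind-syntomic cover} is a filtered direct limit of syntomic covers. By limit arguments \cite[Tags 07C3, 0C33]{SP}, ind-syntomic covers are stable under base change, composition, and filtered direct limits, hence also under arbitrary tensor products. Adjoining a root of a monic polynomial is a syntomic cover.

A Noetherian local ring is a \emph{complete intersection} if its completion is the quotient of a complete, regular, local ring by a regular sequence. The target of a flat local map of Noetherian local rings is a complete intersection if the source and the closed fiber are \cite[Tag 09Q7]{SP}. In particular, a local, finite, syntomic algebra over a complete intersection is a complete intersection of the same dimension.

\section{The commutative algebra of \texorpdfstring{$p$}{p}-closed rings}\label{sec:rings}

We prove the one property of $p$-closed rings that we need in \S\ref{sec:radicals} and construct such rings in \S\ref{sec:andre}.

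\subsection{Radicals of root ideals}\label{sec:radicals}

In a perfect $\bF_p$-algebra, a sum of radical ideals is radical. Proposition~\ref{radical} is a substitute for this in mixed characteristic.

\begin{pp}[Absolutely integrally closed rings]\label{aic}
A ring is \emph{absolutely integrally closed} if every monic polynomial over it has a root. This property passes to quotients and localizations. The local rings of such a ring are strictly Henselian, and an absolutely integrally closed domain is normal with an algebraically closed fraction field \cite[Tag 0DCK]{SP}.
\end{pp}

\begin{defn}
A ring $A$ is \emph{$p$-closed} if it is absolutely integrally closed and either
\begin{enumerate}[label=(\roman*)]
\item $A$ is a perfect $\bF_p$-algebra; or
\item $A$ is $p$-torsion free and contains every $t\in A[\frac1p]$ with $t^p\in A$.
\end{enumerate}
An ideal $I$ of a ring is a \emph{root ideal} if it is generated by $\{y^p\mid y\in I\}$.
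\end{defn}

Radical ideals of absolutely integrally closed rings are root ideals. So are sums of root ideals, and so is the ideal generated by a compatible system of $p$-power roots of an element. If $I\subset J$ and both $I$ and $J/I$ are root ideals, then so is $J$.

\begin{prop}\label{radical}
For a root ideal $I$ of a $p$-closed ring $A$, multiplication by $p$ is bijective on $\sqrt I/I$.
\end{prop}

\begin{proof}
Every element of $A$ is a $p$-th power, so every $x\in I$ is a sum of $p$-th powers of elements of $I$. Hence $x\in y^p+pI$ for some $y\in I$. By iteration,
\begin{equation}\label{eq:roots}
\text{for every $x\in I$ and every $q$, there is a $y\in I$ with $x\in y^q+pI$.}
\end{equation}
If $A$ is perfect and $x^q\in I$, then this gives $x^q=y^q$, so $x=y\in I$. Thus $\sqrt I=I$ in this case.

Assume now that $A$ is $p$-torsion free and fix compatible roots $p^{1/q}\in A$. By definition, $x^q\in pA$ implies $x\in p^{1/q}A$. We claim that, for $w\in A$,
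\begin{equation}\label{eq:torsion}
pw\in I\quad\Longrightarrow\quad p^{1/p}w\in I.
\end{equation}
Indeed, write $pw=y^p+pz$ with $y,z\in I$. Then $y=p^{1/p}v$ with $v\in A$, and division by $p^{(p-1)/p}$ gives $p^{1/p}w=v^{p-1}y+p^{1/p}z\in I$.

Let $x\in A$ satisfy $x^q\in I$. By \eqref{eq:roots}, there is a $y\in I$ with $(x-y)^q\in pA$, so $x-y=p^{1/q}v$ with $v\in A$. Since $pv^q=(x-y)^q\in I$, we get $p^{1/p}v^q\in I$ from \eqref{eq:torsion}. Thus $x':=p^{1/(pq)}v$ satisfies
\[
x'^q\in I\quad\text{and}\quad x\equiv p^{(p-1)/(pq)}x'\bmod I.
\]
Repeating this step $pq$ times gives $x\in p\sqrt I+I$, which is the surjectivity.

For the injectivity, let $x\in\sqrt I$ satisfy $px\in I$ and write $x\equiv pw\bmod I$. Then $p^2w\in I$, and two applications of \eqref{eq:torsion} give $p^{2/p}w\in I$. Hence $pw\in I$, so $x\in I$.
\end{proof}

\subsection{Andr\'e's lemma without completions}\label{sec:andre}

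To build a $p$-closed cover of a ring, we present it as a hypersurface in a ring with a Frobenius lift, adjoin roots of polynomials compatibly with this lift, and make the lift bijective.

\begin{pp}[Frobenius lifts]\label{lifts}
Let $\Lambda$ be a $p$-torsion free ring with a \emph{Frobenius lift}, that is, an endomorphism $\varphi$ with $\varphi(x)\equiv x^p\bmod p$. Set $\delta(x):=(\varphi(x)-x^p)/p$. We use the following standard facts \cite{Joy85}, in which $k$ is a perfect field of characteristic $p$.
\begin{enumerate}[label=(\alph*)]
\item\label{L-a} The difference $\varphi^i(x)-p^i\delta^i(x)$ is an integral polynomial without constant term in $x,\delta(x),\dotsc,\delta^{i-1}(x)$.
\item\label{L-b} Every ring map $\Lambda\to k$ lifts to a $\varphi$-equivariant ring map $\Lambda\to W(k)$.
\item\label{L-c} The map $w\mapsto(\delta^i(w)\bmod p)_{0\le i\le n}$ induces a bijection $W(k)/p^{n+1}\to k^{n+1}$ that sends $0$ to $0$.
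\end{enumerate}
Here \ref{L-a} follows by induction on $i$, \ref{L-b} is the universal property of Witt vectors, and \ref{L-c} follows from the congruence $\delta(w+p^mv)\equiv\delta(w)+p^{m-1}\varphi(v)\bmod p^m$ for $m\ge1$.

We will consider elements $\xi\in\Lambda$ such that
\begin{equation}\label{eq:dist}
\varphi^j(\xi)-\xi^{p^j}\in p\Lambda^\times\quad\text{for every}\quad j\ge1.
\end{equation}
This condition is preserved by $\varphi$-equivariant ring maps.
\end{pp}

\begin{eg}\label{examples}
For the following rings $\fS$, the Frobenius lift $\varphi\colon\fS\to\fS$ that raises the variables to their $p$-th powers is an ind-syntomic cover, because it amounts to adjoining $p$-th roots of the variables. Moreover, $\xi$ satisfies \eqref{eq:dist}: the element $(\varphi^j(\xi)-\xi^{p^j})/p$ becomes $1-p^{p^j-1}$ when the $x_i$, respectively $u$, are set to zero.
\begin{enumerate}[label=(\arabic*)]
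\item\label{E-1} $\fS=W(k)\llbracket x_1,\dotsc,x_N\rrbracket$ with $k$ perfect, and $\xi=p-g$ with $g\in(x_1,\dotsc,x_N)$. The ring $\fS/(\xi)$ is regular of dimension $N$. Every complete, regular, local ring $S$ of dimension $N$ with residue field $k$ arises in this way: send the $x_i$ to a regular system of parameters and choose $g$ that maps to $p$. If $p=0$ in $S$, then we choose $g=0$.
\item\label{E-2} $\fS$ is a polynomial ring over $\bZ[u]_{(p,u)}$ in any set of variables, and $\xi=p-u$. The ring $\fS/(\xi)$ is the polynomial ring over $\bZ_{(p)}$ in the same variables.
\end{enumerate}
\end{eg}

\begin{lemma}\label{one-root}
Let $\Lambda$ be as in \S\ref{lifts}, let $\xi\in\Lambda$ satisfy \eqref{eq:dist}, and let $P\in\Lambda[T]$ be monic. There is an ind-syntomic cover $\Lambda\to D_P$ with a compatible Frobenius lift such that $P$ has a root in $D_P/(\xi)$.
\end{lemma}

\begin{proof}
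Extend $\varphi$ to $E:=\Lambda[T,y_0,y_1,\dotsc]$ by $\varphi(T):=T^p$ and $\varphi(y_i):=y_i^p+py_{i+1}$, so that $y_i=\delta^i(y_0)$. Set
\[
g_i:=\delta^i(P(T)-\xi y_0)\in\Lambda[T,y_0,\dotsc,y_i]\quad\text{and}\quad D_P:=E/(g_0,g_1,\dotsc).
\]
Since $\varphi(g_i)=g_i^p+pg_{i+1}$, the lift $\varphi$ descends to $D_P$, and $T$ is a root of $P$ in $D_P/(\xi)$. The ring $D_P$ is the direct limit of the
\[
D_n:=\Lambda[T,y_0,\dotsc,y_n]/(g_0,\dotsc,g_n),
\]
which are given by $n+1$ equations in $n+2$ variables. We will show that every geometric fiber of $\Lambda\to D_n$ is nonempty of dimension $1$. Then $D_n$ is a relative global complete intersection, hence a syntomic cover \cite[Tag 00SW]{SP}. Fix a map $\Lambda\to k$ to an algebraically closed field.

Suppose that $p\ne0$ in $k$. By \S\ref{lifts}\ref{L-a}, we may use $T$ and the $z_i:=\varphi^i(y_0)$ as coordinates, and the equations become
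\[
\varphi^i(P(T))=\varphi^i(\xi)z_i\quad\text{for}\quad0\le i\le n.
\]
The left sides are monic polynomials in $T$. By \eqref{eq:dist} and its images under the powers of $\varphi$, at most one $\varphi^i(\xi)$ vanishes in $k$. If none does, then the fiber is the $T$-line. If one does, then $T$ is confined to a nonempty finite set, the corresponding $z_i$ is free, and the other coordinates are determined by $T$.

Suppose that $p=0$ in $k$ and lift the map to $\Lambda\to W(k)$ by \S\ref{lifts}\ref{L-b}. For $t\in k$ with Teichm\"uller lift $[t]$ and $w\in W(k)$, the assignment $T\mapsto[t]$, $y_i\mapsto\delta^i(w)$ defines a $\varphi$-equivariant map $E\to W(k)$. Thus \S\ref{lifts}\ref{L-c} identifies the $k$-points of the fiber with the pairs
\[
(t,w)\in k\times W(k)/p^{n+1}\quad\text{such that}\quad P([t])\equiv\xi w\bmod p^{n+1}.
\]
By \eqref{eq:dist}, the valuation of $\xi$ in $W(k)$ is $0$ or $1$. In the first case, the fiber maps bijectively to the $T$-line. In the second, the condition says that $t$ is a root of $P$ in $k$ and prescribes $w\bmod p^n$ in terms of $t$. In other words, $y_0,\dotsc,y_{n-1}$ are determined by $t$ and $y_n$ is free.
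\end{proof}

\begin{thm}\label{andre}
Let $\fS$ be a $p$-torsion free ring with a Frobenius lift $\varphi$ that is an ind-syntomic cover, and let $\xi\in\fS$ satisfy \eqref{eq:dist}. If $\xi=p$ or if $\fS/(\xi)$ is $p$-torsion free, then $\fS/(\xi)$ has a $p$-closed ind-syntomic cover.
\end{thm}

\begin{proof}
Let $\Lambda$ be an ind-syntomic cover of $\fS$ with a compatible Frobenius lift. By Lemma~\ref{one-root}, the tensor product $\Lambda'$ over $\Lambda$ of the $D_P$ for all monic $P\in\Lambda[T]$ is another such cover. So is
\[
\Lambda'':=\varinjlim(\Lambda'\xrightarrow{\varphi}\Lambda'\xrightarrow{\varphi}\cdots),
\]
because the structure map of the $m$-th term factors as $\fS\xrightarrow{\varphi^m}\fS\to\Lambda'$. Starting from $\fS$, iterate the operation $\Lambda\mapsto\Lambda''$ and let $\Lambda_\infty$ be the direct limit. Then $\varphi$ is bijective on $\Lambda_\infty$, and $A:=\Lambda_\infty/(\xi)$ is an absolutely integrally closed, ind-syntomic cover of $\fS/(\xi)$.

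If $\xi=p$, then $A$ is perfect. Otherwise $A$ is $p$-torsion free, and we set $\pi:=\varphi^{-1}(\xi)$. Applying $\varphi^{-1}$ to \eqref{eq:dist} with $j=1$ shows that $\pi^p\in pA^\times$ in $A$. If $x\in A$ satisfies $x^p\in pA$, then a lift $\tilde x\in\Lambda_\infty$ satisfies $\varphi(\tilde x)\in(p,\xi)$, so $\tilde x\in(p,\pi)$, and hence $x\in\pi A$. Consequently, if $t=x/\pi^m\in A[\frac1p]$ has $t^p\in A$ and $m\ge1$, then $m$ can be lowered. Thus $t\in A$.
\end{proof}

\begin{cor}\label{covers-exist}\hfill
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{C-a} A complete, regular, local ring with a perfect residue field of characteristic $p$ has a $p$-closed ind-syntomic cover.
\item\label{C-b} Every $\bZ_{(p)}$-algebra has an ind-syntomic cover that is a quotient of a $p$-closed ring.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{andre} to Example~\ref{examples}. For \ref{C-b}, write the algebra as a quotient of a polynomial ring over $\bZ_{(p)}$ and base change the cover of the latter.
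\end{proof}

\section{Purity for connected coefficients}

Throughout this section, $(R,\fm)$ is a Noetherian local ring and $G$ is a commutative, finite, flat $R$-group. We collect formal properties of $H^i_\fm(-,G)$ in \S\ref{sec:formal} and then specialize to $G$ with connected closed fiber.

\subsection{Closed covers, thickenings, and syntomic covers}\label{sec:formal}

The lemmas below follow from fppf descent and from a resolution of $G$ by smooth groups.

\begin{pp}[The B\'egueri resolution]\label{begueri}
By \cite[Proposition~2.2.1]{Beg80}, there is an fppf exact sequence
\[
0\to G\to G_0\to G_1\to0
\]
with $G_0$ and $G_1$ commutative, smooth, and affine over $R$. For smooth groups, fppf and \'etale cohomology agree \cite[Th\'eor\`eme~11.7]{Gro68}. Thus, for an $R$-algebra $B$, the derived pushforward of $G$ to the small \'etale site of $B$ is the complex
\[
\sG_B:=[G_0\to G_1]\quad\text{in degrees $0$ and $1$},
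\]
and $H^i_\fm(B,G)$ is its hypercohomology with supports. In particular, $H^i_\fm(-,G)$ commutes with filtered direct limits of $R$-algebras.

For an ideal $I\subset B$, we view $\sG_{B/I}$ on $\Spec(B)$ by pushforward. Its stalk at a strict Henselization $B'$ of $B$ is $[G_0(B'/IB')\to G_1(B'/IB')]$. The map $\sG_B\to\sG_{B/I}$ is termwise surjective by Hensel's lemma, since $G_0$ and $G_1$ are locally \'etale over affine spaces.
\end{pp}

\begin{lemma}\label{MV}
For ideals $I$ and $J$ of an $R$-algebra $B$, there is a long exact sequence
\[
\cdots\to H^i_\fm(B/(I\cap J),G)\to H^i_\fm(B/I,G)\oplus H^i_\fm(B/J,G)\to H^i_\fm(B/(I+J),G)\to\cdots.
\]
\end{lemma}

\begin{proof}
The sequence $0\to\sG_{B/(I\cap J)}\to\sG_{B/I}\oplus\sG_{B/J}\to\sG_{B/(I+J)}\to0$ is termwise exact. Surjectivity was noted in \S\ref{begueri}. The rest holds because $G_0$ and $G_1$ are affine and the identity $B/(I\cap J)=B/I\times_{B/(I+J)}B/J$ persists after \'etale base change.
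\end{proof}

\begin{lemma}\label{nil}
Let $J$ be an ideal of an $R$-algebra $B$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{N-a} If $J^2=0$ and $H^i_\fm(J)=0$ for $i\le n$, then $H^n_\fm(B,G)\to H^n_\fm(B/J,G)$ is injective.
\item\label{N-b} If $J$ consists of nilpotent elements and some $a\in\fm$ acts bijectively on $J$, then $H^i_\fm(B,G)\to H^i_\fm(B/J,G)$ is bijective for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $J^2=0$, then the kernel of $\sG_B\to\sG_{B/J}$ is the complex of quasi-coherent sheaves
\[
[\Lie(G_0)\otimes_RJ\to\Lie(G_1)\otimes_RJ],
\]
and the two Lie algebras are finite free $R$-modules. This gives \ref{N-a}. It also gives \ref{N-b} when $J^2=0$, because an $R[\frac1a]$-module has no local cohomology. In general, the $J$ of \ref{N-b} is the filtered union of its finitely generated $B[\frac1a]$-submodules $J'$. Each $J'$ is a nilpotent ideal of $B$ and $a$ acts bijectively on its powers, so the claim follows by filtering $J'$ by its powers and passing to the limit.
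\end{proof}

\begin{lemma}\label{cover}
Suppose that $R$ is Henselian and that $H^i_\fm(R',G)=0$ for every $i<n$ and every local, finite, syntomic $R$-algebra $R'$. For every ind-syntomic cover $R\to B$, we have
\[
H^n_\fm(R,G)\hra H^n_\fm(B,G).
\]
\end{lemma}

\begin{proof}
By a limit argument, we may assume that $B$ is syntomic. Let $\fq$ be a closed point of the closed fiber of $\Spec(B)$, and let $R'$ be the quotient of $B_\fq$ by lifts of a system of parameters of the complete intersection $B_\fq/\fm B_\fq$. Then $R'$ is flat over $R$ by the slicing criterion \cite[Tag 00MG]{SP}, and it is finite because $R$ is Henselian \cite[Tag 04GG]{SP}. Its closed fiber is a complete intersection, so it is a syntomic cover, and we may replace $B$ by $R'$. The tensor powers of $R'$ are finite products of local, finite, syntomic $R$-algebras. Thus the descent spectral sequence
\begin{equation}\label{eq:descent}
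E_1^{st}=H^t_\fm(R'^{\otimes_R(s+1)},G)\Rightarrow H^{s+t}_\fm(R,G)
\end{equation}
vanishes in the rows $t<n$, and its edge map in degree $n$ is injective.
\end{proof}

\subsection{Vanishing in all degrees}\label{sec:vanishing}

For the rest of this section, we assume that $R/\fm$ has characteristic $p$ and that \emph{the closed fiber of $G$ is connected}. Equivalently, $G(L)=0$ for every field $L$ over $R/\fm$. This assumption enters only through the following lemma.

\begin{lemma}\label{domain}
If an $R$-algebra $D$ is an absolutely integrally closed domain, then $H^i_\fm(D,G)=0$ for every $i$.
\end{lemma}

\begin{proof}
Let $L$ be the fraction field of $D$. The local rings of $D$ are strictly Henselian, so the cohomology of $\sG_D$ may be computed in the Zariski topology. They are also normal with the algebraically closed fraction field $L$. Hence every $G$-torsor over one of them has an $L$-point, and every such point extends uniquely to a section because the torsor is finite. Thus, on the Zariski site, $G_0\to G_1$ is surjective and its kernel is the constant sheaf with value $G(L)$. Since $\Spec(D)$ is irreducible, this sheaf is flasque, so
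\[
R\Gamma(U,G)=G(L)\quad\text{for every nonempty open}\quad U\subset\Spec(D).
\]
If $\fm D\neq0$, then the complement of $V(\fm D)$ is nonempty and the claim follows. If $\fm D=0$, then it follows from $G(L)=0$.
\end{proof}

\begin{thm}\label{vanishing}
If an $R$-algebra $B$ is the quotient of a $p$-closed ring $A$ by a root ideal $I$, then
\[
H^i_\fm(B,G)=0\quad\text{for every}\quad i.
\]
\end{thm}

The ring $A$ itself need not be an $R$-algebra.

\begin{proof}
Since $p\in\fm$, Proposition~\ref{radical} and Lemma~\ref{nil}\ref{N-b} give
\begin{equation}\label{eq:reduce}
H^i_\fm(A/J,G)\isomto H^i_\fm(A/\sqrt J,G)\quad\text{for every root ideal}\quad J\supset I.
\end{equation}
It therefore suffices to show that $H^n_\fm(A/J,G)=0$ for every radical ideal $J\supset I$. We use induction on $n$, the case $n<0$ being trivial.

Suppose that $\alpha\in H^n_\fm(A/J,G)$ is nonzero. Since cohomology commutes with filtered direct limits, Zorn's lemma lets us enlarge $J$ until it is maximal among the radical ideals modulo which $\alpha$ is nonzero. The ideal $J$ is proper and, by Lemma~\ref{domain}, it is not prime. Choose $x,y\notin J$ with $xy\in J$ and set $J_1:=\sqrt{J+(x)}$ and $J_2:=\sqrt{J+(y)}$, so that $J=J_1\cap J_2$. Lemma~\ref{MV} gives the exact sequence
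\[
H^{n-1}_\fm(A/(J_1+J_2),G)\to H^n_\fm(A/J,G)\to H^n_\fm(A/J_1,G)\oplus H^n_\fm(A/J_2,G).
\]
The sum $J_1+J_2$ is a root ideal, so the left term vanishes by \eqref{eq:reduce} and the induction hypothesis. The image of $\alpha$ in the right term vanishes by the maximality of $J$. Hence $\alpha=0$, a contradiction.
\end{proof}

\subsection{Passage to the completion}\label{sec:completion}

Theorem~\ref{main} has no excellence hypothesis, so approximation theorems do not reduce it to complete rings. Instead, we factor a completion map into a direct limit of polynomial extensions followed by a surjection of the following kind.

\begin{prop}\label{excision}
Let $C$ be an $R$-algebra and let $K\subset C$ be an ideal on which some $a\in\fm$ acts bijectively. Then
\[
H^i_\fm(C,G)\isomto H^i_\fm(C/K,G)\quad\text{for every}\quad i.
\]
\end{prop}

\begin{proof}
For a flat $C$-algebra $C'$, the pair $(C',KC')$ again satisfies the hypothesis. The functor
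\[
F(C'):=\Fib\bigl(R\Gamma_\fm(C',G)\to R\Gamma_\fm(C'/KC',G)\bigr)
\]
has no cohomology in negative degrees, commutes with filtered direct limits, and satisfies fppf descent. If $H^i(F(C'))=0$ for all $i<n$ and all flat $C'$, then the descent spectral sequence shows that $H^n(F(-))$ sends ind-syntomic covers to injections. By induction on $n$, it therefore suffices to prove that every pair $(C,K)$ satisfies the conclusion after some ind-syntomic cover.

Set $e_0:=0$ and $e_{m+1}:=e_m+p^m$. For $x\in K$, the element $x/a^{e_m}\in K$ is well defined, and the rings
\[
C[t_{x,m}\mid x\in K]\big/\bigl(t_{x,m}^{p^m}-x/a^{e_m}\mid x\in K\bigr),\quad m\ge0,
\]
form a direct system of ind-syntomic covers via $t_{x,m}\mapsto at_{x,m+1}^p$. We replace $C$ by the direct limit and then, using Corollary~\ref{covers-exist}\ref{C-b}, by a further cover that is a quotient of a $p$-closed ring; we replace $K$ by its extension. The ideal $K'$ generated by the $t_{x,m}$ is a root ideal with
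\[
K'=aK'\quad\text{and}\quad K\subset K'\subset\sqrt K.
\]

Let $N\subset C$ be the nilradical. In a reduced ring, $a$ acts bijectively on every ideal $J$ with $J=aJ$, because $x=ay$ and $ax=0$ imply $x^2=0$. Thus $a$ acts bijectively on $(K+N)/N$ and on $(K'+N)/N$, hence also on $K\cap N$ and on $(K'+N)/(K+N)$. By Theorem~\ref{vanishing}, the functor $R\Gamma_\fm(-,G)$ vanishes on $C/N$ and on $C/(K'+N)$. By Lemma~\ref{nil}\ref{N-b}, it then vanishes on $C/(K+N)$. Lemmas~\ref{nil}\ref{N-b} and~\ref{MV} now give
\[
H^i_\fm(C,G)\isomto H^i_\fm(C/(K\cap N),G)\isomto H^i_\fm(C/K,G).\qedhere
\]
\end{proof}

The ring $C$ in the next proof is an infinite affine blowup of the kind that appears, following Gabber and Ramero, in \cite[\S2.3]{CS24}.

\begin{cor}\label{complete}
If $R$ is Cohen--Macaulay, then $H^i_\fm(R,G)\hra H^i_\fm(\wh R,G)$ for every $i$.
\end{cor}

\begin{proof}
The ring $\wh R$ is obtained by completing successively along the members of a system of parameters, and these are nonzerodivisors in every flat $R$-algebra. Thus it suffices to prove the injectivity for the $a$-adic completion $B\to\wh B$ of a Noetherian $R$-algebra $B$ in which $a\in\fm$ is a nonzerodivisor.

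For $b\in\wh B$ and $m\ge0$, choose $b_m\in B$ with $b\equiv b_m\bmod a^m\wh B$. In the polynomial ring $B[\frac1a][X_b\mid b\in\wh B]$, set
\[
X_{b,m}:=\frac{X_b-b_m}{a^m},\qquad C_m:=B[X_{b,m}\mid b\in\wh B],\qquad C:=\bigcup_{m\ge0}C_m.
\]
Since $X_{b,m}\in aX_{b,m+1}+B$, the union is increasing and $C=B+aC$. Each $B\to C_m$ is a polynomial extension, so it has a retraction. Hence $H^i_\fm(B,G)\hra H^i_\fm(C,G)$.

The assignment $X_b\mapsto b$ defines a surjection $C\to\wh B$; let $K$ be its kernel. If $r+ay\in K$ with $r\in B$ and $y\in C$, then $r$ maps into $a\wh B$, so $r\in aB$. Thus $K\subset aC$. Since $a$ is a nonzerodivisor in $C$ and in $\wh B$, it acts bijectively on $K$. Proposition~\ref{excision} gives $H^i_\fm(C,G)\cong H^i_\fm(\wh B,G)$.
\end{proof}

\subsection{The connected case of the purity theorem}\label{sec:connected}

It remains to map a complete intersection to a ring as in Theorem~\ref{vanishing} without losing cohomology classes.

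\begin{pp}[Enlarging the residue field]\label{residue}
Every Noetherian local ring $(R,\fm)$ has an integral, ind-syntomic cover that is Noetherian and local, whose maximal ideal is generated by $\fm$, and whose residue field is an algebraic closure of $R/\fm$. It is obtained by transfinitely adjoining roots of monic polynomials that are irreducible over the residue field \cite[Chapitre~0, Proposition~10.3.1 and its proof]{EGAIII}. This cover has the same dimension as $R$, and it is regular, or a complete intersection, if $R$ is.
\end{pp}

\begin{thm}\label{connected}
Let $(R,\fm)$ be a complete intersection of dimension $d$ and residue characteristic $p$, and let $G$ be a commutative, finite, flat $R$-group with connected closed fiber. Then $H^n_\fm(R,G)=0$ for $n<d$, and also for $n=d$ if $R$ is regular.
\end{thm}

\begin{proof}
We use induction on $n$, for all $R$ and $G$ at once; the case $n<0$ is trivial. Since $n\le d$, the induction hypothesis makes Lemma~\ref{cover} available for Henselian complete intersections of dimension $d$. By Corollary~\ref{complete} and Lemma~\ref{cover}, we may complete $R$, pass to the cover of \S\ref{residue}, and complete again. Then
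\[
R=S/(f_1,\dotsc,f_c)
\]
for a regular sequence $f_1,\dotsc,f_c$ in a complete, regular, local ring $S$ with an algebraically closed residue field. If $R$ is regular, then we take $c=0$.

Let $A$ be a $p$-closed ind-syntomic cover of $S$, supplied by Corollary~\ref{covers-exist}\ref{C-a}. Choose compatible roots $f_j^{1/q}\in A$ and consider the $R$-algebras
\[
B_q:=A/(f_1^{1/q},\dotsc,f_c^{1/q}).
\]
Lemma~\ref{cover} gives $H^n_\fm(R,G)\hra H^n_\fm(B_1,G)$, and Theorem~\ref{vanishing} gives $\varinjlim_qH^n_\fm(B_q,G)=0$. This settles the case $c=0$. In the remaining case we have $n<d$, and it suffices to show that
\[
H^n_\fm(B_1,G)\to H^n_\fm(B_q,G)\quad\text{is injective for every $q$.}
\]

Set $g_j:=f_j^{1/q}$ and let $r_1,\dotsc,r_d\in S$ lift a system of parameters of $R$. Every permutation of $f_1,\dotsc,f_c,r_1,\dotsc,r_d$ is $S$-regular, hence $A$-regular. By \cite[Tag 07DV]{SP}, so is every permutation of $g_1^{e_1},\dotsc,g_c^{e_c},r_1,\dotsc,r_d$ whenever $1\le e_j\le q$. We pass from $B_1$ to $B_q$ through the rings $A/(g_1^{e_1},\dotsc,g_c^{e_c})$, lowering one exponent $e_j\ge2$ by $1$ at a time. The kernel of such a step has square zero and is isomorphic, via multiplication by $g_j^{e_j-1}$, to
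\[
A/(g_1^{e_1},\dotsc,g_{j-1}^{e_{j-1}},g_j,g_{j+1}^{e_{j+1}},\dotsc,g_c^{e_c}).
\]
The sequence $r_1,\dotsc,r_d$ is regular on this module, so its local cohomology vanishes in degrees $<d$. By Lemma~\ref{nil}\ref{N-a}, each step is injective on $H^n_\fm(-,G)$.
\end{proof}

\section{Purity for \'etale coefficients}\label{sec:etale}

In characteristic $p$, purity for $\bZ/p\bZ$ follows from the Artin--Schreier sequence. We give a replacement for this sequence in mixed characteristic in \S\ref{sec:AS}, treat constant coefficients in \S\ref{sec:constant}, and assemble the proof of Theorem~\ref{main} in \S\ref{sec:end}.

\subsection{An Artin--Schreier triangle in mixed characteristic}\label{sec:AS}

We rescale the coordinate of $\bZ/p\bZ$ to make the closed fiber connected, and then measure the effect on cohomology.

\begin{pp}[The group $G_\pi$]\label{Gpi}
Let $(R,\fm)$ be a $p$-torsion free Noetherian local ring and let $\pi\in\fm$ satisfy $\pi^{3p}\mid p$, so that $\pi$ is a nonzerodivisor. Identify $\bZ/p\bZ$ with the spectrum of $\bZ_{(p)}[t]/(\prod_{i=0}^{p-1}(t-i))$. By interpolation, its group law is $t_1+t_2+p\,c(t_1,t_2)$ for a polynomial $c$ over $\bZ_{(p)}$ of degree $<p$ in each variable. The substitution $x=\pi t$ gives
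\[
G_\pi:=\Spec\Bigl(R[x]\big/\Bigl(\prod_{i=0}^{p-1}(x-i\pi)\Bigr)\Bigr)\quad\text{with the law}\quad x_1+x_2+p\pi\,c\Bigl(\frac{x_1}\pi,\frac{x_2}\pi\Bigr),
\]
in which the last term lies in $\pi^pR[x_1,x_2]$. This law is well defined and makes $G_\pi$ a commutative group, with inversion given by multiplication by $p-1$, as one may check after inverting $\pi$. The homomorphism $\bZ/p\bZ\to G_\pi$ given by $x=\pi t$ is an isomorphism over $R[\frac1\pi]$. Over $R/(\pi^p)$, the group $G_\pi$ is the kernel of the isogeny
\[
\wp\colon\bG_a\to\bG_a,\qquad\wp(x):=x^p-\pi^{p-1}x.
\]
In particular, its closed fiber is connected. We form the complexes of \S\ref{begueri} for $G=G_\pi$. Since $\wp(\pi y)=\pi^p(y^p-y)$, we obtain a map
\begin{equation}\label{eq:map}
\sG_R\to\sG_{R/(\pi^p)}\simeq[\sO/\pi^p\xrightarrow{\wp}\sO/\pi^p]\to[\sO/\pi\xrightarrow{\wp}\sO/\pi^p]=:\sQ
\end{equation}
in the derived category of \'etale sheaves on $\Spec(R)$. All of these complexes lie in degrees $0$ and $1$.
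\end{pp}

\begin{prop}\label{triangle}
The fiber of \eqref{eq:map} is $\bZ/p\bZ$. In particular, there are exact sequences
\begin{equation}\label{eq:AS}
H^{i-1}_\fm(R,\sQ)\to H^i_\fm(R,\bZ/p\bZ)\to H^i_\fm(R,G_\pi).
\end{equation}
\end{prop}

\begin{proof}
We check this at a strict Henselization $B$ of $R$ at a prime. If $\pi\in B^\times$, then the claim is clear. Otherwise, we must show that
\[
G_\pi(B)\to\Ker(\wp\colon B/\pi\to B/\pi^p)
\]
is surjective with kernel $\bZ/p\bZ$, and that $H^1(B,G_\pi)\to H^1(B/\pi^p,G_\pi)$ is bijective. The latter map is surjective by \S\ref{begueri}.

Let $X$ be a $G_\pi$-torsor over $B$ that is trivial modulo $\pi^p$. By Nakayama's lemma, $X=\Spec(B[x]/(h))$ for a monic $h$ of degree $p$ with $h\equiv\wp\bmod\pi^p$. If $x_0\in B$ satisfies $\wp(x_0)\in\pi^pB$, then $\pi^{-p}h(x_0+\pi y)$ is a monic polynomial in $B[y]$ and
\[
\pi^{-p}h(x_0+\pi y)\equiv y^p-y+\pi^{-p}h(x_0)\bmod\pi.
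\]
The right side is separable and $B$ is strictly Henselian, so $h$ has exactly $p$ roots in $x_0+\pi B$. The case $x_0=0$ shows that $X$ is trivial, which is the injectivity on $H^1$. The case $X=G_\pi$ gives the assertion about $G_\pi(B)$.
\end{proof}

\begin{cor}\label{Zp-special}
Let $(R,\fm)$ be a complete intersection of dimension $d$ and residue characteristic $p$. If $R$ is an $\bF_p$-algebra or is $p$-torsion free, then $H^i_\fm(R,\bZ/p\bZ)=0$ for $i<d$.
\end{cor}

\begin{proof}
For an $\bF_p$-algebra, use the Artin--Schreier sequence and the vanishing of $H^i_\fm(R)$ for $i<d$. If $R$ is $p$-torsion free, then the tensor powers of $R[\pi]/(\pi^{3p}-p)$ over $R$ are local, $p$-torsion free complete intersections of dimension $d$. By \eqref{eq:descent}, we may therefore assume that $R$ contains a $\pi$ as in \S\ref{Gpi}. For $i<d$, the left term of \eqref{eq:AS} vanishes because $R/\pi$ and $R/\pi^p$ have depth $d-1$, and the right term vanishes by Theorem~\ref{connected}.
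\end{proof}

\subsection{Constant coefficients}\label{sec:constant}

For constant coefficients, Mayer--Vietoris reduces purity to the case of hypersurfaces. This reduction and the treatment of an invertible $\ell$ follow \cite[\S3.2]{CS24}.

\begin{pp}[Inputs from \'etale cohomology]\label{quoted}
Let $\ell$ be a prime and let $(S,\fn)$ be a strictly Henselian, Noetherian, local ring.
\begin{enumerate}[label=(\alph*)]
\item\label{Q-a} (Formal base change, \cite[Corollary~6.6.4]{Fuj95}.) We have $H^i_\fn(S,\bZ/\ell\bZ)\cong H^i_\fn(\wh S,\bZ/\ell\bZ)$ for every $i$.
\end{enumerate}
The other three inputs are theorems of Gabber that concern only the case when $\ell$ is invertible in $S$. In them, $S$ is complete and regular of dimension $N$, and $j\colon\Spec(S[\frac1f])\hra\Spec(S)$ is the open immersion defined by an $f\in\fn$.
\begin{enumerate}[label=(\alph*),resume]
\item\label{Q-b} (Absolute purity, \cite{Fuj02}, \cite[Expos\'e~XVI, Th\'eor\`eme~3.1.1]{ILO14}.) We have $H^i_\fn(S,\bZ/\ell\bZ)=0$ for $i\ne2N$.
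\item\label{Q-c} (Affine Lefschetz, \cite[Expos\'e~XV, Corollaire~1.2.4]{ILO14}.) We have $H^i(S[\frac1f],\bZ/\ell\bZ)=0$ for $i>N$.
\item\label{Q-d} (Local duality, \cite[Expos\'e~XVII, Th\'eor\`eme~0.2]{ILO14} with \cite[Expos\'e~I, (4.2.2)]{SGA5}.) The groups $H^i_\fn(S,j_!(\bZ/\ell\bZ))$ and $H^{2N-i}(S[\frac1f],\bZ/\ell\bZ)$ are dual.
\end{enumerate}
\end{pp}

\begin{prop}\label{constant}
For a strictly Henselian complete intersection $(R,\fm)$ and any prime $\ell$, we have
\[
H^i_\fm(R,\bZ/\ell\bZ)=0\quad\text{for}\quad i<\dim(R).
\]
\end{prop}

\begin{proof}
By \S\ref{quoted}\ref{Q-a}, we may complete $R$. It then suffices to show that, for a complete, strictly Henselian, regular, local ring $(S,\fn)$ of dimension $N$ and nonzero $f_1,\dotsc,f_c\in\fn$ with $c\ge1$,
\[
H^i_\fn(S/(f_1,\dotsc,f_c),\bZ/\ell\bZ)=0\quad\text{for}\quad i<N-c.
\]
(A regular $R$ is covered by writing it as $R\llbracket t\rrbracket/(t)$.) We omit the coefficients from the notation and use induction on $c$. If $c>1$, then set $I:=(f_1,\dotsc,f_{c-1})$ and $J:=(f_c)$. Since \'etale cohomology ignores nilpotents, Lemma~\ref{MV} gives the exact sequence
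\[
H^i_\fn(S/I)\oplus H^i_\fn(S/J)\to H^i_\fn(S/(I+J))\to H^{i+1}_\fn(S/IJ).
\]
The ideal $IJ$ has $c-1$ nonzero generators, so the outer terms vanish by induction. We are left with a single equation $f$, which we may assume to be squarefree, and with $i<N-1$.

If $\ell$ is invertible in $S$, then consider the exact sequence
\[
H^i_\fn(S)\to H^i_\fn(S/(f))\to H^{i+1}_\fn(S,j_!(\bZ/\ell\bZ)).
\]
The left term vanishes by \S\ref{quoted}\ref{Q-b}. The right term vanishes by \S\ref{quoted}\ref{Q-c} and \ref{Q-d}, because $2N-i-1>N$.

If $\ell=p$ is the residue characteristic, then write $f=f'f''$, where $f'$ is the product of those prime factors of $f$ that divide $p$. Then $S/(f')$ is an $\bF_p$-algebra and $S/(f'')$ is $p$-torsion free. If $f'$ or $f''$ is a unit, then Corollary~\ref{Zp-special} applies to $S/(f)$. Otherwise, $S/(f',f'')$ is a complete intersection $\bF_p$-algebra of dimension $N-2$, and Corollary~\ref{Zp-special} gives the vanishing of the outer terms of the exact sequence
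\[
H^{i-1}_\fn(S/(f',f''))\to H^i_\fn(S/(f))\to H^i_\fn(S/(f'))\oplus H^i_\fn(S/(f'')).\qedhere
\]
\end{proof}

\begin{prop}\label{constant-regular}
For a strictly Henselian, regular, local ring $(R,\fm)$ of dimension $d>0$ and any prime $\ell$, we have
\[
H^d_\fm(R,\bZ/\ell\bZ)=0.
\]
\end{prop}

\begin{proof}
By \S\ref{quoted}\ref{Q-b}, we may assume that $\ell=p$ is the residue characteristic. Proposition~\ref{constant} makes Lemma~\ref{cover} available with $n=d$. Thus, by \S\ref{residue} and \S\ref{quoted}\ref{Q-a}, we may assume that $R$ is complete with an algebraically closed residue field $k$. Write $R=\fS/(\xi)$ as in Example~\ref{examples}\ref{E-1} and set
\[
\ov\fS:=\fS/(p)=k\llbracket x_1,\dotsc,x_d\rrbracket\quad\text{and}\quad M:=H^d_{(x_1,\dotsc,x_d)}(\ov\fS).
\]
The monomials in which all exponents are negative form a $k$-basis of $M$. Frobenius multiplies their degrees by $p$, so, since $d>0$, it has no nonzero fixed point on $M$. If $\xi=p$, then the claim follows from the Artin--Schreier sequence.

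Otherwise, $R$ is $p$-torsion free, so the image $\ov\xi\in\ov\fS$ of $\xi$ is nonzero. The map $\varphi^3$ induces a finite syntomic cover $R\to R':=\fS/(\varphi^3(\xi))$, and by Lemma~\ref{cover} it suffices to treat $R'$. This ring is again of the form in Example~\ref{examples}\ref{E-1}, so it is regular. Let $\pi\in R'$ be the residue class of $\xi\in\fS$. By \eqref{eq:dist}, $\pi^{p^3}$ is a unit multiple of $p$, so $\pi^{3p}\mid p$ and
\[
R'/(\pi^e)=\fS/(p,\xi^e)=\ov\fS/(\ov\xi{}^e)\quad\text{for}\quad1\le e\le p^3.
\]
We use \eqref{eq:AS} for $R'$ and $i=d$. Its right term vanishes by the regular case of Theorem~\ref{connected}. By depth, its left term is the kernel of
\begin{equation}\label{eq:kernel}
\wp\colon H^{d-1}_{(x_1,\dotsc,x_d)}(\ov\fS/(\ov\xi))\to H^{d-1}_{(x_1,\dotsc,x_d)}(\ov\fS/(\ov\xi{}^p)).
\end{equation}
On $\Spec(\ov\fS)$, the maps $y\mapsto y^p-y$ and $\wp\colon x\mapsto x^p-\ov\xi{}^{p-1}x$ define a morphism of exact sequences of abelian sheaves from
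\[
0\to\sO\xrightarrow{\ov\xi}\sO\to\sO/\ov\xi\to0\qquad\text{to}\qquad0\to\sO\xrightarrow{\ov\xi{}^p}\sO\to\sO/\ov\xi{}^p\to0.
\]
The connecting map of the first sequence is injective in degree $d-1$, so it embeds the kernel of \eqref{eq:kernel} into the group of Frobenius fixed points of $M$, which is zero.
\end{proof}

\subsection{The end of the proof}\label{sec:end}

The connected-\'etale sequence combines the two cases.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k$ be the residue field of $R$ and let $R^{\mathrm{sh}}$ be a strict Henselization. It is a complete intersection of the same dimension as $R$, and it is regular if $R$ is. The local-to-global spectral sequence for the \'etale cohomology with supports of $\sG_R$ reads
\[
H^s(\mathrm{Gal}(k^{\mathrm{sep}}/k),H^t_\fm(R^{\mathrm{sh}},G))\Rightarrow H^{s+t}_\fm(R,G),
\]
so we may assume that $R$ is strictly Henselian. Then $G$ is an extension of a constant group by a finite flat group $G^0$ with connected closed fiber. If $k$ has characteristic $0$, then $G^0=0$; otherwise, Theorem~\ref{connected} applies to $G^0$. The constant quotient is a successive extension of groups $\bZ/\ell\bZ$, to which Propositions~\ref{constant} and~\ref{constant-regular} apply. The long exact sequences of cohomology with supports give the claim.
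\end{proof}

\end{document}
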